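\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}
\newtheorem*{thmMain}{Theorem \ref{thm:main}}
\newtheorem*{corSphere}{Corollary \ref{cor:sphere}}
\newtheorem*{Quest}{Question}
\theoremstyle{definition}
\newtheorem{Definition}[thm]{Definition}
\newtheorem*{Defin}{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\zed}{\mathbb Z}
\newcommand{\que}{\mathbb Q}
\newcommand{\real}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sgn}{\operatorname{sign}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Mutant knots with different unknotting numbers}
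\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gordon and Luecke proved that every mutant of a knot with unknotting number one has unknotting number one. We show that the corresponding statement is false for every $n\ge2$: there are infinitely many pairs of mutant knots $K,K'$ with $u(K)=n<u(K')$. This answers a question of Boileau. For $n=2$ the knots are hyperbolic, and algebraic in the sense of Conway.

The lower bound on $u(K')$ comes from an obstruction to unknotting that uses a cyclic branched cover of odd prime order, together with the action of the covering group on a definite 4--manifold.
\end{abstract}

\maketitle

\section{Introduction}

Wendt showed \cite{We} that the homology of the double branched cover of a knot $K$ gives a lower bound for its unknotting number $u(K)$. Much of what has been learned about $u(K)$ since then also comes from the double branched cover. For instance, Cochran and Lickorish \cite{CL} applied Donaldson's theorem to 4--manifolds that it bounds, and Ozsv\'ath and Szab\'o \cite{OS2} and Owens \cite{Ow} used its Heegaard Floer correction terms. Other bounds come from the signature, and from the Jones polynomial (Traczyk \cite{Tr}). None of these can distinguish a knot from its mutants.

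Boileau asked \cite[Problem 1.69(C)]{Ki} whether the unknotting number is itself invariant under mutation. Gordon and Luecke \cite[Theorem 7.1]{GL} proved that if $u(K)=1$ then $u(K')=1$ for every mutant $K'$ of $K$. Their proof shows that an unknotting arc can be moved off any essential Conway sphere, apart from exceptions related to the knots of Eudave-Mu\~noz \cite{EM}. For knots with larger unknotting number the question has remained open. It was in the course of a computer search for a counterexample that Brittenham and Hermiller discovered that unknotting number is not additive \cite[Section 3]{BH}.

We show that the theorem of Gordon and Luecke is best possible.

\begin{thmMain}
For every $n\ge2$ there are infinitely many pairs of mutant knots $K,K'$ in $S^3$ with $u(K)=n$ and $u(K')>n$. For $n=2$, both knots can be taken to be hyperbolic and algebraic.
\end{thmMain}

The examples with $n=2$ are the numerator closures
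\[
K_k=N(B+X_k+Y_k+Z)\,,\qquad K_k'=N(X_k+B+Y_k+Z)
\]
for suitable large $k$. Here $B$, $X_k$, $Y_k$ are rational tangles and $Z$ is a Montesinos tangle of length~2; see Definition~\ref{def:knots}. In Section~3 we describe two crossing changes that cancel $B$ against $Z$. They take $K_k$ to $N(X_k+Y_k)$, which is the unknot. In $K'_k$ the cancelling pairs $\{B,Z\}$ and $\{X_k,Y_k\}$ separate each other. Separating cancelling pairs is a known way for mutation to destroy sliceness (Herald, Kirk and Livingston \cite{HKL}).

The main work is to show that $u(K'_k)>2$. The signature and the Jones polynomial imply that if two crossing changes unknot $K'_k$ then both crossings are positive. This produces a definite 4--manifold with an action of $\zed/61$, whose boundary does not depend on $k$. Its intersection lattice contains long chains of vectors of norm~2. In Section~4 we show that the inequality of Ozsv\'ath and Szab\'o \cite{OS1} forces such chains to lie in a diagonal summand. No correction terms need to be computed. Section~5 turns this into a condition on the linking numbers of certain curves in the branched cover. We calculate these linking numbers in Section~6. They depend on the order of the four tangles, and in Section~7 we show that the condition fails for $K'_k$.

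Correction terms of higher order branched covers were used by Cochran, Harvey and Horn \cite{CHH} to obstruct slicing a knot in a definite 4--manifold, and Borodzik and Friedl \cite{BF} suggested that higher cyclic covers should carry further information about unknotting numbers.

Combined with \cite{GL}, the examples show that Conway spheres cannot always be avoided when $u(K)=2$.

\begin{corSphere}
For infinitely many $k$, the knot $K_k$ has an essential Conway sphere that meets every arc along which a crossing change lowers $u(K_k)$.
\end{corSphere}

We do not determine $u(K')$ exactly, and we make no attempt to find the smallest $k$ that works.

\section{Preliminaries}

A \emph{tangle} will be a tangle in the 3--ball with four endpoints, marked $NW$, $NE$, $SE$, $SW$. We write $T+T'$ for the horizontal sum, $T*T'$ for the vertical sum with $T$ on top, and $N(T)$ for the numerator closure. The rational tangle with fraction $x\in\que\cup\{\infty\}$ is denoted by $[x]$; see \cite{C,KL}. Our convention is that $[0]$ is two horizontal arcs, and $[1]$ is a single crossing whose overstrand joins $NW$ to $SE$. For $m\in\zed$,
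\[
[m]+[x]=[m+x]\,,\qquad [1/m]*[x]=\Big[\frac1{m+1/x}\Big]\,.
\]
A \emph{mutant} of a knot is obtained by rotating a tangle in it through $\pi$ about a coordinate axis. Rational tangles are unchanged by these rotations. Hence interchanging two adjacent rational summands of a horizontal sum is a mutation.

\begin{Defin}
An oriented tangle is \emph{forward} if its strands enter at $NW,SW$ and leave at $NE,SE$. It is \emph{odd} if, in addition, it has no closed components and joins $NW$ to $SE$.
\end{Defin}

With the forward orientation, the crossing $[1]$ is positive.

Let $\omega=e^{i\theta}$, where $0<|\theta|\le\pi$. Throughout the paper we write
\[
\tau=e^{i\theta/2}\,,\qquad z=\tau-\bar\tau\,,\qquad \kappa=|1-\omega|^2=-z^2=2-2\cos\theta\,.
\]
If $V$ is a Seifert matrix for a knot $K$, let $H(\omega)=(1-\omega)V+(1-\bar\omega)V^T$. Its signature is the Levine--Tristram signature $\sigma_\omega(K)$, and $\sigma=\sigma_{-1}$. The Alexander polynomial is normalized so that $\Delta_K(\omega)$ is the Conway polynomial $\nabla_K(z)$. If $\omega$ has prime order, then $\Delta_K(\omega)\ne0$ and
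\begin{equation}\label{eq:sign}
\sgn\Delta_K(\omega)=(-1)^{\sigma_\omega(K)/2}\,.
\end{equation}
For such $\omega$, changing a positive crossing increases $\sigma_\omega$ by $0$ or $2$. Also, $\sigma(K)\equiv2\pmod4$ if and only if $\det K\equiv3\pmod4$. The double branched cover, the Jones polynomial and the signature are invariant under mutation; see \cite{Li,CoL}.

Let $d(K)$ be the dimension of the first homology of the double branched cover of $K$ with $\zed/3$ coefficients. The space of Fox 3--colorings of $K$ has dimension $d(K)+1$. A crossing change alters $d$ by at most~1, so $u(K)\ge d(K)$ \cite{We}.

The next lemma rests on Traczyk's criterion \cite{Tr}, whose proof we recall.

\begin{lem}\label{lem:signs}
Suppose that $K$ can be unknotted by changing $n$ positive crossings, that $d(K)=n$, and that $\sigma(K)=-2(n-1)$. Let $K'$ be a mutant of $K$. Then $u(K)=n$, and either $u(K')>n$ or $K'$ can be unknotted by changing $n$ positive crossings.
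\end{lem}

\begin{proof}
Since $d(K')=d(K)=n$, we have $u(K)=n$ and $u(K')\ge n$. Suppose that $n$ crossing changes unknot $K'$. Since $\sigma(K')=-2(n-1)$, at most one of the crossings is negative.

Each of the changes lowers $d$ by~1. At $t=e^{i\pi/3}$ the Jones polynomial of a link with $c$ components is $\pm i^{c-1}(i\sqrt3)^d$ \cite{LM}. So each change divides this value by $\pm i\sqrt3$. Take absolute values in the skein relation $t^{-1}V_+-tV_-=(t^{1/2}-t^{-1/2})V_0$. Since $|i\sqrt3+t^2|=\sqrt7$ is not a power of $\sqrt3$, the divisor is $i\sqrt3$ for a positive crossing and $-i\sqrt3$ for a negative one. Thus the Jones polynomial determines the parity of the number of negative crossings. Comparing with $K$, this number is even, and so it is zero.
\end{proof}

\section{A pair of crossing changes}

The following lemma uses the deformation of Conway's polyhedron $6^{**}$ into an algebraic diagram \cite[Figure 10]{C}. The same deformation is used in \cite[Sections 10 and 12]{GL} to exhibit the unknotting crossing of the knots of Eudave-Mu\~noz.

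\begin{lem}\label{lem:move}
For any tangles $P,Q,R,S$, there are two crossing changes that take $N(P+Q+(R*S))$ to
\[
N\Big(\big([-\tfrac12]*P\big)+\big([\tfrac12]*Q\big)+\big(([2]+R)*([-2]+S)\big)\Big)\,.
\]
If the first link is oriented so that $P$, $Q$ and $S$ are forward, then both of the crossings to be changed are positive.
\end{lem}

\begin{proof}
Define a diagram in $\real^2\cup\{\infty\}$ as follows. Put tangles $P_0,Q_0,R_0,S_0$ in small disks centered at $(-1,0)$, $(1,0)$, $(0,1)$, $(0,-1)$ respectively. Outside these disks the diagram consists of the unit circle and the two coordinate axes. The vertical axis passes over the horizontal axis at both $0$ and $\infty$. Each axis contributes an \emph{inner} strand, through $0$, and an \emph{outer} strand, through $\infty$. The markings are given by the table.
\[
\begin{array}{c|cccc}
 & NW & NE & SE & SW\\ \hline
P_0 & \text{outer} & \text{to }R_0 & \text{inner} & \text{to }S_0\\
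Q_0 & \text{to }R_0 & \text{outer} & \text{to }S_0 & \text{inner}\\
R_0 & \text{inner} & \text{to }P_0 & \text{outer} & \text{to }Q_0\\
S_0 & \text{to }Q_0 & \text{outer} & \text{to }P_0 & \text{inner}
\end{array}
\]

Swing the outer horizontal strand underneath the upper half of the diagram until it runs just above the inner horizontal strand. It now crosses under the unit circle once next to $P_0$ and once next to $Q_0$. Absorb these crossings into the two tangles, which become $[1]*P_0$ and $[-1]*Q_0$. Next swing the inner vertical strand to the right, over $[-1]*Q_0$. It now crosses over the unit circle once next to $R_0$ and once next to $S_0$, and these tangles become $[-1]+R_0$ and $[1]+S_0$. No other crossings remain, and the diagram is
\[
N\Big(([1]*P_0)+([-1]*Q_0)+\big(([-1]+R_0)*([1]+S_0)\big)\Big)\,.
\]
If we first change the crossings at $0$ and $\infty$, the same two moves can be made with ``over'' and ``under'' interchanged. This changes each of the four new crossings. Now take $P_0=[-1]*P$, $Q_0=[1]*Q$, $R_0=[1]+R$ and $S_0=[-1]+S$.

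If $P,Q,S$ are forward, then both horizontal strands run from $P_0$ to $Q_0$, the inner vertical strand runs from $R_0$ to $S_0$, and the outer one runs from $S_0$ to $R_0$. So the crossings at $0$ and $\infty$ are positive.
\end{proof}

\begin{Definition}\label{def:knots}
Let
\[
B=\Big[\frac{365}3\Big]\,,\qquad R=\Big[-\frac94\Big]\,,\qquad S=\Big[\frac{3771}{1703}\Big]\,,\qquad Z=R*S\,,
\]
and for $k\ge1$ let
\[
X_k=\Big[\frac{10k}{10k(2k+1)+1}\Big]\,,\qquad Y_k=\Big[-\frac1{2k+1}\Big]\,.
\]
Define $K_k=N(B+X_k+Y_k+Z)$ and $K'_k=N(X_k+B+Y_k+Z)$.
\end{Definition}

The tangle $R$ joins its endpoints as $[\infty]$ does, $X_k$ as $[0]$ does, and $B,S,Y_k,Z$ as $[1]$ does. Hence $K_k$ and $K'_k$ are knots. We orient them so that all four summands are forward; then $S$ is also forward. Clearly $K'_k$ is a mutant of $K_k$. The fractions come from the expressions
\begin{equation}\label{eq:BS}
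B=[\tfrac23]+[121]\,,\qquad S=[2]+\Big([\tfrac14]*\big([2]+([-\tfrac12]*[-121])\big)\Big)\,.
\end{equation}
The number $121$ is chosen because it is $1$ modulo $3$ and $-1$ modulo $2\cdot61$.

\begin{lem}\label{lem:cancel}
For any forward tangle $T$, changing two positive crossings takes $N(B+T+Z)$ to $N(T)$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:move} with $P=[\frac23]$ and $Q=[121]+T$. We have $[-\frac12]*P=[-2]$ and $[2]+R=[-\frac14]$. By \eqref{eq:BS},
\[
([2]+R)*([-2]+S)=[2]+([-\tfrac12]*[-121])\,.
\]
The summands $[-2]$ and $[2]$ cancel, leaving $N\big(([\frac12]*Q)+([-\frac12]*[-121])\big)$. Now the two vertical full twists cancel, leaving $N(Q+[-121])=N(T)$.
\end{proof}

\begin{lem}\label{lem:Kk}
Suppose $k\equiv1\pmod3$. Then $K_k$ can be unknotted by changing two positive crossings, $d(K_k)=2$, and $\sigma(K_k)=-2$. The knots $K_k$ and $K'_k$ are hyperbolic, and $\det K_k$ is strictly increasing in $k$.
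\end{lem}

\begin{proof}
The fractions of $X_k$ and $Y_k$ have sum $-1/m$, where $m=(2k+1)(10k(2k+1)+1)$ is the product of their denominators. So $N(X_k+Y_k)$ is the unknot, and the first statement follows from Lemma~\ref{lem:cancel}.

A rational tangle whose numerator is divisible by $3$ has a 3--coloring with any given color on both top ends and any given color on both bottom ends. If the denominator is divisible by $3$, the same holds for the left and right ends \cite{KL}. The numerators of $R$ and $S$, and the denominators of $B$ and $Y_k$, are divisible by~3. So $K_k$ has a coloring that is $1$ on the two strands between $R$ and $S$, and $0$ outside $Z$. It has another that is $1$ on $X_k$ and $0$ on $Z$. Together with the constant coloring these are independent. Hence $2\le d(K_k)\le u(K_k)\le2$.

Without cancelling common factors, the fraction of $Z$ is $33939/243$. Therefore
\[
\det K_k=3\cdot m\cdot243\,\Big(\frac{365}3-\frac1m+\frac{33939}{243}\Big)=190512\,m-729\equiv3\pmod4\,.
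\]
Since $-4\le\sigma(K_k)\le0$, it follows that $\sigma(K_k)=-2$.

The double branched cover of either knot is a union of two Seifert fiber spaces over the disk, with three and two exceptional fibers. It is irreducible, so the knots are prime. A prime algebraic knot is hyperbolic unless it is a torus knot (Bonahon and Siebenmann; see \cite[Theorem 1.5]{FG}), and torus knots have $d\le1$.
\end{proof}

\section{Long chains in definite lattices}

Let $\LL$ be a positive definite integral lattice, with dual $\LL^*\subset\LL\otimes\que$. An element $\xi\in\LL^*$ is \emph{characteristic} if $\langle\xi,v\rangle\equiv|v|^2\pmod2$ for all $v\in\LL$. Elkies \cite{El} showed that a unimodular lattice is diagonal if all its characteristic elements have $|\xi|^2\ge\rk\LL$; see Owens and Strle \cite{OSt} for other determinants. We need a statement that allows a bounded error in this inequality.

Let $A_{k-1}\subset\zed^k$ be the lattice of vectors whose coordinates have sum zero. Let $w_1,\dots,w_k$ be the orthogonal projections of the standard basis vectors to $A_{k-1}\otimes\que$; we call these the \emph{weights}. Then $|w_j|^2=1-1/k$, and the vectors $w_j-w_{j'}$ generate $A_{k-1}$. The map $v\mapsto\langle v,w_1\rangle$ identifies $A_{k-1}^*/A_{k-1}$ with $\frac1k\zed/\zed$, and the coset corresponding to $x\in[0,1]$ contains a vector $v$ with $|v|^2=kx(1-x)$.

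\begin{lem}\label{lem:lattice}
Given $r\ge1$ and $\delta\ge0$, there is $k_0$ with the following property. Suppose that
\begin{itemize}
\item[(1)] every characteristic $\xi\in\LL^*$ satisfies $|\xi|^2\ge\rk\LL-\delta$;
\item[(2)] $\LL$ contains an orthogonal sum $A=\bigoplus_aA_{k_a-1}$ with at most $r$ summands, where each $k_a\ge k_0$ and $\rk\LL-\rk A\le r$.
\end{itemize}
Let $w_{aj}$, $1\le j\le k_a$, be the weights of the $a$th summand. Then each $w_{aj}$ is the orthogonal projection to $A\otimes\que$ of a unique unit vector $e_{aj}\in\LL$. These vectors are orthonormal, and $e_{aj}-e_{aj'}=w_{aj}-w_{aj'}$.
\end{lem}

\begin{proof}
Let $\mathcal Q$ be the orthogonal complement of $A$ in $\LL$, and let $\pi$ be orthogonal projection to $\mathcal Q\otimes\que$. Since $\mathcal Q$ is primitive, $\pi(\LL^*)=\mathcal Q^*$. By Hermite's reduction theorem, $\mathcal Q$ has a basis $\{q_l\}$ whose dual basis $\{q_l^*\}$ satisfies $|q_l|\,|q_l^*|\le h$, where $h$ depends only on $r$. Since $|q_l|\ge1$, we have $|q_l^*|\le h$. Put
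\[
\varepsilon=\big(((r+4)^2h^2+\delta+r)/k_0\big)^{1/2}\,,
\]
and choose $k_0\ge2$ so large that $r\varepsilon<1/4$. For $x\in\real/\zed$ let $\|x\|$ be its distance from~$0$.

Let $\xi$ be characteristic. It pairs evenly with $A$, so the projection of $\xi/2$ to $A\otimes\que$ lies in $A^*$. Let $x_a\in[0,1]$ represent $\langle\xi/2,w_{a1}\rangle$ modulo~1. Adding a suitable element of $2A$ to $\xi$ and applying (1) gives
\[
|\pi\xi|^2+\sum_a4k_ax_a(1-x_a)\ \ge\ \rk\LL-\delta\ \ge\ \sum_ak_a-r-\delta\,.
\]
Hence, for each $a$,
\begin{equation}\label{eq:char}
4k_a\,\big\|\langle\xi/2,w_{a1}\rangle-\tfrac12\big\|^2\le|\pi\xi|^2+\delta+r\,.
\end{equation}

Fix $a$, and define a homomorphism $\chi\colon\LL^*\to\real/\zed$ by $\chi(v)=\langle v,w_{a1}\rangle$. The characteristic elements form a coset of $2\LL^*$, so there is one, $\xi_0$, with $|\pi\xi_0|\le rh$. Applying \eqref{eq:char} to $\xi_0$ and to $\xi_0+2v$ shows that
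\[
\|\chi(v)\|\le\varepsilon\quad\text{whenever}\quad|\pi v|\le2h\,.
\]
Since $\varepsilon<1/4$, if $\|jx\|\le\varepsilon$ for $j=1,\dots,m$ then $\|x\|\le\varepsilon/m$. It follows that $\chi$ vanishes on $\ker\pi$, and so is defined on $\mathcal Q^*$. Taking $m=\lceil|q_l|\rceil\le2|q_l|$, it also follows that $\chi(q_l^*)$ is represented by a real number $t_l$ with $|t_l|\le\varepsilon/|q_l|$.

Let $v_a=\sum_lt_lq_l$. Then $|v_a|\le r\varepsilon<1/4$, and $\chi(v)\equiv\langle v,v_a\rangle$ for all $v\in\LL^*$. So $e_{aj}=w_{aj}-v_a$ pairs integrally with $\LL^*$, and therefore lies in $\LL$. Now $|e_{aj}|^2=1-1/k_a+|v_a|^2$ is an integer strictly between $0$ and $2$, so it is~1. No two of the $e_{aj}$ are equal or opposite, and hence they are orthogonal. Finally, any unit vector projecting to $w_{aj}$ is within distance $2|v_a|<1$ of $e_{aj}$, which gives uniqueness.
\end{proof}

\section{Cyclic branched covers}

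Let $q$ be an odd prime and $J$ a knot. Let $\Sigma$ be the $q$--fold cyclic branched cover of $J$, a rational homology sphere, and let $t$ generate the covering group. Let $c_1\cup\dots\cup c_n$ be a trivial link in $S^3$, disjoint from $J$, with $\lk(c_a,J)=0$ for all $a$. Choose a lift $\tilde c_a\subset\Sigma$ of each $c_a$. For $\omega^q=1$ define a Hermitian matrix $\Lambda(\omega)$ by
\[
\Lambda_{ab}(\omega)=-\sum_{h=0}^{q-1}\lk_\Sigma(\tilde c_a,t^h\tilde c_b)\,\omega^h\,.
\]
Here the self-linking of $\tilde c_a$ is taken with the lift of the zero framing. Note that $\Lambda(1)=0$.

Suppose the $c_a$ are disjoint from a Seifert surface $F$ for $J$, and let $v_a$ be the vector of linking numbers of $c_a$ with a basis of $H_1(F)$. For lifts in a common sheet, the formula of Przytycki and Yasuhara \cite[Theorems 3.2 and 4.1]{PY} says that, up to transposing $\Lambda$,
\begin{equation}\label{eq:PY}
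\Lambda_{ab}(\omega)=\kappa\,v_a^TH(\omega)^{-1}v_b\qquad(\omega\ne1)\,.
\end{equation}
Doing $-1/k$--surgery on $c_a$ adds $k$ right-handed full twists to the strands that it encircles, and adds $k\,v_av_a^T$ to the Seifert matrix.

\begin{thm}\label{thm:obstruction}
Let $n\ge1$, and suppose that $\sigma_\omega(J)=0$ for all $\omega\ne1$ with $\omega^q=1$. Then there is $k_0$, depending only on $J$, $q$ and $n$, with the following property.

Let $c_1,\dots,c_n$ be as above, and let $K$ be obtained from $J$ by $-1/k_a$--surgery on each $c_a$, where $k_a\ge k_0$. Suppose that $K$ can be unknotted by changing $n$ positive crossings. Then there is an $n\times n$ matrix $\alpha$ over $\zed[t]/(t^q-1)$ such that the matrices
\[
G(\omega)=\Lambda(\omega)-\alpha(\omega)-\alpha(\omega)^*-\alpha(\omega)\diag(k_1,\dots,k_n)\,\alpha(\omega)^*\,,\qquad\omega^q=1\,,
\]
satisfy the following.
\begin{itemize}
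\item[(1)] Each $G(\omega)$ is positive semidefinite.
\item[(2)] Let $\omega\ne1$. Let $p\equiv-1\pmod q$ be a prime not dividing $|H_1(\Sigma)|$, and let $\mathfrak p$ be a prime of $\zed[\omega]$ over $p$. Then $\det G(\omega)$ is zero or has even valuation at $\mathfrak p$.
\end{itemize}
\end{thm}

\begin{proof}
Attach $(-1)$--framed 2--handles to $S^3\times I$ along $k_a$ parallel copies of each $c_a$. This takes $J$ to $K$. A positive crossing is changed by $(-1)$--surgery on an unknotted circle that has linking number zero with the knot, so $n$ more such handles take $K$ to the unknot. Cap off with a 4--ball. We get a simply connected, negative definite 4--manifold $W$, with $b_2(W)=n+\sum k_a$, in which $J$ bounds a smooth null-homologous disk.

Let $\widetilde W$ be the $q$--fold cyclic cover of $W$ branched over this disk. Then $\partial\widetilde W=-\Sigma$, and $b_1(\widetilde W)=0$ because $q$ is prime. Each of the $q$ eigenspaces of $t$ on $H_2(\widetilde W;\mathbb C)$ has dimension $b_2(W)$. The signature of the $\omega$--eigenspace is $\sigma(W)$ if $\omega=1$, and differs from $\sigma(W)$ by $\pm\sigma_\omega(J)$ otherwise (Viro \cite{Vi}; compare \cite[Section 6]{CHH}). So $\widetilde W$ is negative definite.

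Let $\LL$ be $H_2(\widetilde W)/\text{torsion}$, with the negative of the intersection form. Its determinant divides $|H_1(\Sigma)|$. By \cite[Theorem 9.6]{OS1}, every spin$^c$ structure $\mathfrak s$ on $\widetilde W$ satisfies
\[
c_1(\mathfrak s)^2+b_2(\widetilde W)\le4d(-\Sigma,\mathfrak s|_\Sigma)\,,
\]
where the right-hand side is four times a correction term of $-\Sigma$. There are only finitely many of these. So hypothesis (1) of Lemma~\ref{lem:lattice} holds, with $\delta$ depending only on $J$ and $q$.

Extend the cores of the handles attached along the copies of $c_a$ to $\partial W$, and take the lifts whose boundaries are parallel to $\tilde c_a$. These define elements $y_{aj}\in\LL^*$, $1\le j\le k_a$, with
\begin{equation}\label{eq:gram}
\langle y_{aj},t^hy_{bj'}\rangle=\delta_{ab}\,\delta_{jj'}\,\delta_{h0}-\lk_\Sigma(\tilde c_a,t^h\tilde c_b)\,.
\end{equation}
The differences $t^h(y_{aj}-y_{aj'})$ are represented by spheres, so they lie in $\LL$. By \eqref{eq:gram} they span an orthogonal sum $A$, consisting of $q$ copies of $A_{k_a-1}$ for each $a$. Also $\rk\LL-\rk A=2qn$. Let $k_0$ be given by Lemma~\ref{lem:lattice} with $r=2qn$. By the uniqueness in that lemma, the unit vectors that it provides are permuted by $t$. Thus we have orthonormal vectors $t^he_{aj}\in\LL$ with $e_{aj}-e_{aj'}=y_{aj}-y_{aj'}$.

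Let $\LL_0$ be the orthogonal complement of all these vectors in $\LL$. It has the same determinant as $\LL$, and each eigenspace of $t$ on $\LL_0\otimes\mathbb C$ has dimension $n$. Put $E_a=\sum_je_{aj}$. The vector $y_{aj}-e_{aj}$ does not depend on $j$, and by \eqref{eq:gram} it is orthogonal to $A$. Since it lies in $\LL^*$, we can write
\begin{equation}\label{eq:y}
y_{aj}=e_{aj}+\sum_b\alpha_{ab}(t)E_b+n_a\,,\qquad\alpha_{ab}\in\zed[t]/(t^q-1)\,,\quad n_a\in\LL_0\otimes\que\,.
\end{equation}

Let $(v,w)_\omega=\sum_h\langle v,t^hw\rangle\omega^h$. This is $q$ times the Hermitian inner product of the projections of $v$ and $w$ to the $\omega$--eigenspace. By \eqref{eq:gram} we have $(y_{aj},y_{bj'})_\omega=\delta_{ab}\delta_{jj'}+\Lambda_{ab}(\omega)$. Substituting \eqref{eq:y} gives
\[
G_{ab}(\omega)=(n_a,n_b)_\omega\,.
\]
This proves (1).

For (2), note that $\bar{\mathfrak p}=\mathfrak p$, since $p\equiv-1\pmod q$. Let $\mathcal O$ be the completion of $\zed[\omega]$ at $\mathfrak p$. It is a direct factor of $\zed_p[t]/(t^q-1)$, invariant under $t\mapsto t^{-1}$. The corresponding summand of $\LL_0\otimes\zed_p$ is therefore an orthogonal summand, and it is free of rank $n$ over $\mathcal O$. The form $(\ ,\ )_\omega$ is unimodular on it, because $p$ does not divide the determinant of $\LL_0$. If $C$ is the matrix expressing the $n_a$ in terms of an $\mathcal O$--basis, then $\det G(\omega)$ is a unit times $\det C\cdot\overline{\det C}$.
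\end{proof}

\section{Some tangle calculations}

In this section we compute $\Lambda$ for the knots $K'_k$. We assume $0<|\theta|<\pi$.

Modulo the Conway skein relation, forward tangles span a 2--dimensional complex algebra, in which multiplication is horizontal sum. It has basis $[0],[1]$, and multiplication by $[1]$ has the distinct eigenvalues $\tau$ and $-\bar\tau$. Let $g$ be the homomorphism from this algebra to $\mathbb C$ with $g([1])=\tau$. For an odd tangle $T$, the coefficient of $[1]$ is $\Delta_{N(T)}(\omega)$, and the coefficient of $[0]$ is an odd polynomial in $z$, hence imaginary. Therefore
\begin{equation}\label{eq:closure}
\Delta_{N(T)}(\omega)=\Re g(T)\big/\cos\tfrac\theta2\,.
\end{equation}
For odd $m$, the relation $[1/(m+2)]=[1/m]+z[0]$ in the algebra gives
\begin{equation}\label{eq:column}
g([1/m])=\cos\tfrac\theta2+im\sin\tfrac\theta2\,.
\end{equation}

Let $T_1,\dots,T_r$ be odd tangles, where $r$ is odd. In the ball containing $T_a$ choose a connected oriented surface $F_a$, bounded by $T_a$ and the arcs $NW$--$NE$ and $SW$--$SE$ of the boundary sphere. Joining the $F_a$ to an upper disk and a lower disk, as for a pretzel knot, gives a Seifert surface $F$ for $N(T_1+\dots+T_r)$. Choose a path through each $F_a$ from top to bottom. Then
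\[
H_1(F)=\Big\{f\in\zed^r:\sum f_a=0\Big\}\oplus\bigoplus_aH_1(F_a)\,,
\]
where $f_a$ is the number of times a cycle runs along the $a$th path. We call the vectors $f$ \emph{flows}.

\begin{lem}\label{lem:pretzel}
Suppose each $\Delta_{N(T_a)}(\omega)\ne0$. After eliminating the summands $H_1(F_a)$ from $-\frac2\kappa H(\omega)$, the form that remains on flows (the Schur complement) is, up to transposition, the restriction of the matrix $M$ with
\[
M_{aa}=m_a\,,\qquad M_{ab}=i\cot\tfrac\theta2\,\sgn(b-a)\quad(a\ne b)\,.
\]
Here $m_a$ is real, and $\gamma_a=\cos\frac\theta2+im_a\sin\frac\theta2$ is equal to $g(T_a)/\Delta_{N(T_a)}(\omega)$.
\end{lem}

\begin{proof}
The paths lie in disjoint balls. So the Seifert form on flows is that of a pretzel surface,
\[
(f,f')\mapsto-\tfrac12\sum_al_af_af'_a\pm\tfrac12\sum_{a,b}\sgn(b-a)f_af'_b\,,
\]
where the odd integer $l_a$ records the framing of the $a$th path. Since $2\sin\theta/\kappa=\cot\frac\theta2$, this gives the stated form with $l_a$ in place of $m_a$. A cycle in $F_a$ has zero linking with cycles in the other $F_b$, and its linking with a flow $f$ depends only on $f_a$. Hence eliminating $H_1(F_a)$ changes only the $a$th diagonal entry, and the resulting number $m_a$ depends only on $F_a$ and $\omega$.

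Taking determinants, the value at $\omega$ of the Alexander polynomial of $N(T_1+\dots+T_r)$ is $\prod_a\Delta_{N(T_a)}(\omega)$ times a function of $(m_1,\dots,m_r)$ that is affine in each variable. If $T_a=[1/m]$ and $F_a$ is a twisted band then $m_a=m$. So by \eqref{eq:closure} and \eqref{eq:column} this function is $\Re(\gamma_1\cdots\gamma_r)/\cos\frac\theta2$. Now apply this to $N(T_a)$ and to $N(T_a+[1]+[1])$, and compare with \eqref{eq:closure}. We find that $x=g(T_a)-\Delta_{N(T_a)}(\omega)\gamma_a$ satisfies $\Re x=\Re(\omega x)=0$. Hence $x=0$.
\end{proof}

From now on $q=61$. For $\omega\ne1$ with $\omega^{61}=1$, put
\[
\beta=1+\kappa\omega\,,\qquad\zeta=1+6\kappa(1-\bar\omega^2)\,,\qquad D=1+\kappa+18\kappa^2\,.
\]
Multiplying out, we get
\begin{equation}\label{eq:eta}
\begin{gathered}
\Re(\beta\zeta)=1+\kappa\cos\theta+12\kappa\sin^2\theta\,,\qquad\Im(\beta\zeta)=\kappa(13+6\kappa)\sin\theta\,,\\
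\Re(\bar\tau\beta\zeta)=D\cos\tfrac\theta2\,.
\end{gathered}
\end{equation}

\begin{lem}\label{lem:g}
If $\omega^{61}=1$ and $\omega\ne1$, then $g(B)=\bar\tau^3\beta$ and $g(Z)=\tau^3\zeta$.
\end{lem}

\begin{proof}
Since $\tau^{122}=(-\bar\tau)^{122}=1$, the forward tangles $[122]$ and $[0]$ are skein equivalent. As $B=[-\frac13]+[122]$, we get $g(B)=2\bar\tau-\tau=\bar\tau^3\beta$.

The operations that build $S$ from $[-121]$ in \eqref{eq:BS} preserve the forward orientation. So we may replace $[-121]$ by $[1]$. This replaces $S$ by $[2]+[\frac15]$, for which $g=\omega(\tau+2z)$, and whose numerator closure has Conway polynomial $1-3\kappa$. With its orientation in $Z$, the tangle $R=[-2]+[-\frac14]$ is skein equivalent to the linear combination $(1+2\kappa)[\infty]-2z[0]$. Now $[\infty]*S=S$, while $[0]*S$ is $[0]$ with the knot $N(S)$ tied in one strand. Hence
\[
g(Z)=(1+2\kappa)\,\omega(\tau+2z)-2z(1-3\kappa)=\tau^3+6\kappa z(1+\omega)=\tau^3\zeta\,.\qedhere
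\]
\end{proof}

Let $J=N(B+[-1]+Z)$.

\begin{lem}\label{lem:J}
If $\omega^{61}=1$ and $\omega\ne1$, then $\sigma_\omega(J)=0$.
\end{lem}

\begin{proof}
For odd $m$ let $J_m=N(B+[1/m]+Z)$, so that $J=J_{-1}$. By Lemma~\ref{lem:cancel}, $\sigma_\omega(J_m)\in\{0,-2,-4\}$. By \eqref{eq:closure}, \eqref{eq:column} and Lemma~\ref{lem:g},
\[
\Delta_{J_m}(\omega)=\Re(\beta\zeta)-m\tan\tfrac\theta2\,\Im(\beta\zeta)\,.
\]
By \eqref{eq:eta} this equals $D>0$ for $m=-1$, and is negative for large $m>0$. For such $m$, \eqref{eq:sign} gives $\sigma_\omega(J_m)=-2$. Since $J$ is obtained from $J_m$ by changing positive crossings, $\sigma_\omega(J)\ge-2$. By \eqref{eq:sign} again, $\sigma_\omega(J)=0$.
\end{proof}

\begin{lem}\label{lem:Lambda}
The knot $K'_k$ is obtained from $J$ by $-1/k$--surgery on $c_1$ and $-1/(5k)$--surgery on $c_2$, where $c_1\cup c_2$ is a trivial link whose components have linking number zero with $J$. If $\omega^{61}=1$ and $\omega\ne1$ then, up to transposition,
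\[
\Lambda(\omega)=\begin{pmatrix}\lambda&\mu\\ \bar\mu&\lambda+\kappa k\end{pmatrix},\qquad
\lambda=\frac{\kappa^2(13+6\kappa)}D\,,\qquad\mu=\pm\omega^j(1-\omega)\frac{\bar\beta\zeta}D\,,
\]
where the sign and $j$ do not depend on $\omega$. Moreover
\begin{equation}\label{eq:lambda}
\lambda=|1-\omega|\,|\beta\zeta-D|\big/D\,.
\end{equation}
\end{lem}

\begin{proof}
Let $U_l=[-1]*\big([-2k]+[-\frac1{2l}]\big)$. Then $X_k=[1]+U_{5k}$ and $U_0=[-1]$. The tangle $U_l$ is spanned in the usual way by a linear plumbing: the half-twisted band of $[-1]$, then an annulus with framing $-k$, then an annulus with framing $l$. Using this surface for $U_0$, let $F$ be the Seifert surface described above for
\[
J=N([1]+U_0+B+[-1]+Z)\,.
\]
Let $c_1$ be a small circle around the band of the fourth tangle, and $c_2$ a small circle around the second annulus of $U_0$. The stated surgeries take $[-1]$ to $Y_k$ and $U_0$ to $U_{5k}$. So they take $J$ to $K'_k$.

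By \eqref{eq:PY}, $\Lambda_{ab}=-2v_a^T\widehat M^{-1}v_b$, where $\widehat M=-\frac2\kappa H(\omega)$. We first invert the form $M$ of Lemma~\ref{lem:pretzel}, with $r=5$. Let $f^b$ be the complex flow for which $(Mf^b)_a-\delta_{ab}$ is independent of $a$. Write $f^b_a=\phi_a-\phi_{a-1}$, with indices modulo~5. Then $\sum_{a'}\sgn(a'-a)f^b_{a'}=2\phi_0-\phi_a-\phi_{a-1}$. After adding a constant to $\phi$, the equations become
\[
\gamma_a\phi_a+\bar\gamma_a\phi_{a-1}=i\sin\tfrac\theta2\,\delta_{ab}\,.
\]
Let $\Gamma=\gamma_1\cdots\gamma_5$ and $\Gamma_b=\Gamma/\gamma_b$. The four equations with $a\ne b$ give $\phi_{b-1}=(\bar\Gamma_b/\Gamma_b)\phi_b$, and then the remaining one gives $\phi_b=i\sin\frac\theta2\,\Gamma_b/(2\Re\Gamma)$. Hence
\[
f^b_b=-\sin\tfrac\theta2\,\frac{\Im\Gamma_b}{\Re\Gamma}\,,\qquad
f^2_4=i\sin\tfrac\theta2\cos\tfrac\theta2\,\frac{\gamma_1\bar\gamma_3\gamma_5}{\Re\Gamma}\,.
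\]
In our case $\gamma_1=\tau$ and $\gamma_2=\gamma_4=\bar\tau$, while $\gamma_3$ and $\gamma_5$ are non-zero real multiples of $\bar\tau^3\beta$ and $\tau^3\zeta$. The real factors cancel, and \eqref{eq:eta} gives
\begin{equation}\label{eq:green}
-2f^2_2=-2f^4_4=2\tan\tfrac\theta2\,\frac{\Im(\beta\zeta)}D=\lambda\,,\qquad
-2f^2_4=\omega^3(1-\omega)\frac{\bar\beta\zeta}D\,.
\end{equation}

Let $x_1,x_2$ be the coordinates on $H_1(F)$ corresponding to the cores of the two annuli. With suitable orientations, linking with $c_1$ is the function $f_4$ and linking with $c_2$ is the function $x_2$. The rows of $\widehat M$ corresponding to the two annuli are
\[
\bar s_1f_2+2k\,x_1+\bar s_2x_2\qquad\text{and}\qquad s_2x_1\,,
\]
where $s_1$ and $s_2$ each have the form $\pm\frac2\kappa(1-\omega^{\pm1})$. Thus $\nu=-s_1/s_2$ has the form $\pm\omega^j$. The vector $\widehat M^{-1}v_1$ has $x_1=0$ and flow $f^4$. The vector $\widehat M^{-1}v_2$ has $x_1=1/s_2$, flow $\nu f^2$, and
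\[
x_2=f^2_2-2k/|s_2|^2=f_2^2-\kappa k/2\,.
\]
The formula for $\Lambda$ now follows from \eqref{eq:green}.

Finally, the last equation in \eqref{eq:eta} gives $(\beta\zeta-D)\cos\frac\theta2=i\tau\Im(\beta\zeta)$. With \eqref{eq:green} this proves \eqref{eq:lambda}.
\end{proof}

\begin{remark}
The factor $\beta$ is conjugated in $\mu$ because $B$ lies between $X_k$ and $Y_k$. For $K_k$ the same calculation gives $\beta\zeta$ in place of $\bar\beta\zeta$. This is the only place where the argument distinguishes the two knots.
\end{remark}

\begin{lem}\label{lem:nounit}
There is no $\epsilon(t)=\pm t^j$ such that
\begin{equation}\label{eq:unit}
|\bar\beta\zeta-\epsilon(\omega)D|\le|\beta\zeta-D|
\end{equation}
for all $\omega\ne1$ with $\omega^{61}=1$.
\end{lem}

\begin{proof}
Since $D>0$, \eqref{eq:unit} is equivalent to $\Re\big(\overline{\epsilon(\omega)}\,\bar\beta\zeta\big)\ge\Re(\beta\zeta)$.

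First take $\theta=2\pi/61$, so that $\kappa<\theta^2<0.011$. Then $\beta$ and $\zeta$ lie in the open first quadrant; let $\varphi$ and $\psi$ be their arguments. By \eqref{eq:eta}, $\Re(\beta\zeta)>1$ and $\Im(\beta\zeta)<\theta/4$. Hence $\varphi+\psi<\theta/4$. The inequality says that
\[
\cos(\psi-\varphi-\arg\epsilon(\omega))\ge\cos(\varphi+\psi)\,.
\]
So the principal argument of $\epsilon(\omega)$ has absolute value at most $2(\varphi+\psi)<\theta/2$. But this argument is an integer multiple of $\theta/2$. Therefore $\epsilon=1$ in $\zed[t]/(t^{61}-1)$.

Now take $\omega$ with $\cos\theta<0$. Then
\[
\Re(\bar\beta\zeta)-\Re(\beta\zeta)=2\Im\beta\,\Im\zeta=24\kappa^2\sin^2\theta\cos\theta<0\,,
\]
a contradiction.
\end{proof}

\section{Main theorem}

To pass from $n=2$ to larger $n$ we will take connected sums with the following knots.

\begin{lem}\label{lem:L}
There is a knot $L_0$, and an unknotted circle $c$ with $\lk(c,L_0)=0$, such that the following hold, where $L_m$ is obtained from $L_0$ by $-1/m$--surgery on $c$.
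\begin{itemize}
\item[(1)] Each $L_m$ can be unknotted by changing one positive crossing, $d(L_m)=1$, and $\sigma(L_m)=-2$.
\item[(2)] If $\omega^{61}=1$ and $\omega\ne1$, then $\sigma_\omega(L_0)=0$, and the $1\times1$ matrix $\Lambda(\omega)$ of $(L_0,c)$ is non-zero.
\end{itemize}
\end{lem}

\begin{proof}
Every Alexander polynomial is realized by a knot with unknotting number~1 \cite{Ko,Sa}. Let $L_0$ be such a knot with $\Delta_{L_0}=t^{61}-1+t^{-61}$. Taking the mirror image if necessary, we may assume that the unknotting crossing is positive.

Thus $L_0$ is obtained from the unknot $U$ by a crossing change along an arc $a$, that is, by surgery on the boundary $C$ of a narrow disk containing $a$. Take two small disks transverse to $a$, coherently oriented, and join them by a band disjoint from $U\cup a$. Choose the band so that the loop formed by its core and the subarc of $a$ between the disks links $U$ once. Let $c$ be the boundary of the resulting disk. Since this disk misses $U$, the same positive crossing change unknots every $L_m$.

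In the infinite cyclic cover of $S^3-U$, the lifts of $c$ bound disjoint disks. Up to a unit, each of the two small disks contributes $1-t$ to the equivariant linking number of $c$ with $C$, and the total is $(1-t)(1+t)$. The surgery presentation of the Alexander module therefore gives
\[
\Delta_{L_m}(t)=t^{61}-1+t^{-61}\pm m(1-t^2)(1-t^{-2})\,.
\]
In particular $\Delta_{L_m}(-1)=-3$, and (1) follows from \eqref{eq:sign}. For $\omega$ as in (2) we have $\Delta_{L_0}(\omega)=1$, so $\sigma_\omega(L_0)=0$. By \eqref{eq:PY}, $\Delta_{L_m}(\omega)=\Delta_{L_0}(\omega)(1+m\Lambda(\omega))$. Hence $|\Lambda(\omega)|=|1-\omega^2|^2\ne0$.
\end{proof}

\begin{thm}\label{thm:main}
For every $n\ge2$ there are infinitely many pairs of mutant knots $K,K'$ in $S^3$ with $u(K)=n$ and $u(K')>n$. For $n=2$, both knots can be taken to be hyperbolic and algebraic.
\end{thm}

\begin{proof}
Let $k\equiv1\pmod3$. Let $K$ and $K'$ be the connected sums of $K_k$ and $K'_k$, respectively, with $n-2$ copies of $L_{5k}$. Then $K'$ is a mutant of $K$. By Lemmas~\ref{lem:Kk} and \ref{lem:L}, $K$ satisfies the hypotheses of Lemma~\ref{lem:signs}, different values of $k$ give different determinants, and for $n=2$ the knots are hyperbolic. It is therefore enough to find infinitely many $k$ for which $K'$ cannot be unknotted by changing $n$ positive crossings.

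Let $J^+$ be the connected sum of $J$ with $n-2$ copies of $L_0$, and let $\Sigma$ be its $61$--fold cyclic branched cover. Note that $J^+$ does not depend on $k$. By Lemmas~\ref{lem:J} and \ref{lem:L} it satisfies the hypothesis of Theorem~\ref{thm:obstruction}. The knot $K'$ is obtained from $J^+$ by surgery on $c_1,\dots,c_n$, with
\[
k_1=k\,,\qquad k_2=\dots=k_n=5k\,.
\]
Here $c_1,c_2$ are as in Lemma~\ref{lem:Lambda}, and the others are copies of $c$. The matrix $\Lambda(\omega)$ is the block sum of the matrix in Lemma~\ref{lem:Lambda} and a non-singular diagonal matrix that does not depend on $k$.

Let $\omega_1=e^{2\pi i/61}$. Then
\[
\det\Lambda(\omega_1)=a_1k+a_0\,,
\]
where $a_0,a_1\in\que(\omega_1+\bar\omega_1)$ do not depend on $k$, and $a_1\ne0$. By Dirichlet's theorem there is a prime $p\equiv-1\pmod{61}$, not dividing $|H_1(\Sigma)|$, and a prime $\mathfrak p$ of $\zed[\omega_1]$ over $p$, at which $a_1$ is a unit and $a_0$ is integral. The prime $p$ is unramified in $\que(\omega_1)$ and splits completely in $\que(\omega_1+\bar\omega_1)$. So after completing at $\mathfrak p$ we have $a_1\in\zed_p^\times$ and $a_0\in\zed_p$. Hence there is a residue class modulo $p^2$ such that, for all $k$ in it,
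\begin{equation}\label{eq:val}
\det\Lambda(\omega_1)\text{ has valuation }1\text{ at }\mathfrak p\,.
\end{equation}

Take $k\equiv1\pmod3$ in this class, and large. Suppose that $K'$ can be unknotted by changing $n$ positive crossings. Let $\alpha$ and $G$ be given by Theorem~\ref{thm:obstruction}.

\begin{claim}\label{claim1}
If $k$ is sufficiently large then $\alpha_{ab}=0$ for $(a,b)\ne(2,1)$, and $\alpha_{21}$ is $0$ or $\pm t^j(1-t)$.
\end{claim}

\begin{proof}
Since $G_{aa}(\omega)\ge0$ and $2\Re x\ge-|x|^2-1$, we have
\[
\sum_b(k_b-1)\,|\alpha_{ab}(\omega)|^2\le\Lambda_{aa}(\omega)+1
\]
for every $61$st root of unity $\omega$, including $1$. The right-hand side is bounded independently of $k$ if $a\ne2$, and is $|1-\omega|^2k+O(1)\le4k+O(1)$ if $a=2$. So for $(a,b)\ne(2,1)$ and $k$ large, $|\alpha_{ab}(\omega)|<1$ for all $\omega$. The mean of $|\alpha_{ab}(\omega)|^2$ is the sum of the squares of the coefficients of $\alpha_{ab}$. Hence $\alpha_{ab}=0$.

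For the remaining entry we get $|\alpha_{21}(\omega)|^2\le|1-\omega|^2+O(1/k)$. Thus $\alpha_{21}(1)=0$, and the sum of the squares of its coefficients is at most~2. So $\alpha_{21}$ is $0$ or $t^j-t^{j'}$ with $j\not\equiv j'$. In the second case, the inequality at $\omega_1$ gives $j-j'\equiv\pm1\pmod{61}$.
\end{proof}

There are now two cases.

\smallskip\noindent\textbf{Case (1)\quad $\alpha_{21}=0$.}
Then $G=\Lambda$, and \eqref{eq:val} contradicts Theorem~\ref{thm:obstruction}(2).

\smallskip\noindent\textbf{Case (2)\quad $\alpha_{21}=\pm t^j(1-t)$.}
For $\omega\ne1$ we have $k|\alpha_{21}(\omega)|^2=\kappa k$. Hence
\[
G_{11}(\omega)=G_{22}(\omega)=\lambda\,,\qquad G_{21}(\omega)=\Lambda_{21}(\omega)-\alpha_{21}(\omega)\,.
\]
By Theorem~\ref{thm:obstruction}(1), $|\Lambda_{21}(\omega)-\alpha_{21}(\omega)|\le\lambda$. Now $\Lambda_{21}$ is $\mu$ or $\bar\mu$, and the set of elements $\pm t^j(1-t)$ is invariant under $t\mapsto t^{-1}$. So by Lemma~\ref{lem:Lambda} there is $\epsilon(t)=\pm t^{j''}$ such that
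\[
|1-\omega|\,|\bar\beta\zeta-\epsilon(\omega)D|\big/D\le\lambda
\]
for all $\omega\ne1$ with $\omega^{61}=1$. By \eqref{eq:lambda}, this contradicts Lemma~\ref{lem:nounit}.

\smallskip
Thus $K'$ cannot be unknotted by changing $n$ positive crossings, and Lemma~\ref{lem:signs} gives $u(K)=n<u(K')$.
\end{proof}

\begin{cor}\label{cor:sphere}
For infinitely many $k$, the knot $K_k$ has an essential Conway sphere that meets every arc along which a crossing change lowers $u(K_k)$.
\end{cor}

\begin{proof}
Take $k$ with $u(K_k)=2<u(K'_k)$, and consider the boundary of the tangle $B+X_k$. This sphere is essential, since $K_k$ is prime and mutation along it changes the knot. Suppose that a crossing change disjoint from it takes $K_k$ to a knot with unknotting number~1. Then the corresponding change takes $K'_k$ to a mutant of that knot, which has unknotting number~1 by \cite[Theorem 7.1]{GL}. Hence $u(K'_k)\le2$, a contradiction.
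\end{proof}

Our argument needs all the crossings in an unknotting sequence to have the same sign, and Lemma~\ref{lem:signs} guarantees this only for sequences of length $n$. So it leaves the following open.

\begin{Quest}
Can the unknotting numbers of mutant knots differ by an arbitrarily large amount?
\end{Quest}

\end{document}
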